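\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\SM}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\rest}{{\restriction}}

\title{Determinacy and non-tame mice from the failure of square without the strong limit hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose $\square_\kappa$ fails at a singular cardinal $\kappa$. With no assumption on cardinal arithmetic, we show that PD holds and that $L(\bR)\vDash AD$ in a small collapse of $V$. If $\kappa$ is countably closed, then either there is a non-tame mouse, or a small collapse of $V$ has an inner model of $AD^+$ whose $\Theta$ has cofinality above $\kappa$. The second alternative is impossible when $\kappa$ is a strong limit, so this extends a theorem of Sargsyan.
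\end{abstract}

The failure of Jensen's principle $\square_\kappa$ at a singular cardinal is one of the main sources of lower bounds for forcing axioms. Recall that $\square_\kappa$ asks for clubs $C_\alpha\subseteq\alpha$ of order type at most $\kappa$, for limit $\alpha<\kappa^+$, such that $C_\beta=C_\alpha\cap\beta$ whenever $\beta$ is a limit point of $C_\alpha$. The core model induction has been applied to its failure in the following two theorems.

\begin{theorem}[Steel, \cite{PFA}]
If $\square_\kappa$ fails at a singular strong limit $\kappa$, then $L(\bR)\vDash AD$.
\end{theorem}

\begin{theorem}[Sargsyan, \cite{Sar}]\label{sar}
If $\square_\kappa$ fails at a singular strong limit $\kappa$, then there is a non-tame mouse.
\end{theorem}

A model of $AD_{\bR}+$``$\Theta$ is regular'' is announced in \cite{Sar} under the same hypothesis. The bounds of \cite{JSSS} and \cite{LSA} use failures of square at several cardinals. In the other direction, Blue, Larson and Sargsyan \cite{BLS} showed that the failure of square everywhere is weaker than a Woodin limit of Woodin cardinals.

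The strong limit hypothesis is used throughout \cite{PFA} and \cite{Sar}. In the introduction of \cite{PFA}, Steel raised the problems of weakening it to countable closure ($\alpha^\omega<\kappa$ for all $\alpha<\kappa$) and of dropping it. To our knowledge, the best lower bound for an arbitrary singular cardinal, even for $\aleph_\omega$, has remained one Woodin cardinal (by \cite{MS}, \cite{SZ} and \cite{JS}). We prove the following.

\begin{theorem}[Main Theorem]\label{main}
Suppose $\kappa$ is a singular cardinal and $\square_\kappa$ fails.
\begin{enumerate}
\item PD holds.
\item For all sufficiently large cardinals $\mu<\kappa$, $L(\bR)\vDash AD$ in $V^{Coll(\omega,\mu)}$.
\item If $\kappa$ is countably closed, then at least one of the following holds.
\begin{enumerate}
\item There is a non-tame mouse.
\item For all sufficiently large $\mu<\kappa$ with $\mu^\omega=\mu$, in $V^{Coll(\omega,\mu)}$ there is an inner model $M\supseteq\bR$ of $AD^+$ with $\cf(\Theta^M)>\kappa$.
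\end{enumerate}
\end{enumerate}
\end{theorem}

In 3(b) we have $\Theta^M\leq(2^\mu)^+$. So 3(b) fails if $\kappa$ is a strong limit, and clause 3 contains Theorem \ref{sar}. Alternative 3(b) gives a model of ZFC in which a determinacy model containing the reals has $\Theta\geq\aleph_{\omega+1}$. We do not know whether that is consistent. Clause 2 settles Steel's problems at the level of consistency strength.

\begin{corollary}
If ZFC is consistent with the failure of $\square_\kappa$ at some singular $\kappa$, then it is consistent with infinitely many Woodin cardinals.
\end{corollary}

\noindent\textbf{Remark.} We follow the plan of \cite{PFA} and \cite{Sar}, replacing the steps which use arithmetic. Countably closed hulls are replaced by pressing down, as in the covering lemmas of Jensen and of Mitchell and Schimmerling \cite{MS}. Models containing $V_\kappa$ are replaced by models whose $H_{\kappa^+}$ is elementary in the true one. To find these we adapt Jensen's proof \cite{Jen} that $\neg\square_\kappa$ makes $\kappa^+$ Mahlo in $L$. The HOD analysis of \cite{Sar} is replaced by a game of Martin and Woodin \cite{MW}, in the form used by Wilson (\cite{Wil}, see also \cite{ASTWZ}). We do not prove that every failure of square at a singular cardinal yields a non-tame mouse; see Section 3.

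\section{Preliminaries}

This section lists what we quote. As in \cite{PFA}, \cite{Sar} and \cite{TW}, fine structure and core model theory are used in their relativizations to operators.

\subsection{Mice and operators}

A \emph{base} is a transitive set equipped with a well-ordering. Throughout, $\Sigma$ is either $\emptyset$ or an iteration strategy with hull condensation for a premouse $\PP\in H_\kappa$. For $\Sigma$-premice see \cite{ST}; the $\emptyset$-premice are the ordinary ones. Put $\chi=|\PP|+\omega$, or $\chi=\omega$ if $\Sigma=\emptyset$. Hulls of $\Sigma$-premice are always taken to include $\PP$ pointwise.

A $\Sigma$-premouse is \emph{locally iterable} if its elementary submodels of size at most $\chi$ are $(\chi^++1)$-iterable as $\Sigma$-premice. We write $Lp^\Sigma(a)$ for the stack of the sound, locally iterable $\Sigma$-premice over $a$ which project to $a$. Thus $Lp(a)=Lp^\emptyset(a)$ is the usual stack of countably iterable mice. For a pointclass or model $\Gamma$, $Lp^\Gamma(a)$ is the stack of the ordinary such premice with $\omega_1$-strategies in $\Gamma$.

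A \emph{$\Sigma$-operator on $H_\lambda$ over $x$} is a function $F$ defined on the bases $a\in H_\lambda$ with $x\in a$, with two properties.
\begin{itemize}
\item For a fixed formula $\varphi$, $F(a)$ is the least level of $Lp^\Sigma(a)$ which projects to $a$ and satisfies $\varphi[a,x]$.
\item $F$ relativizes well: if $a\in b$, then $F(a)$ belongs to every transitive model of ZFC$^-$ containing $F(b)$, and is uniformly definable there from $a$ and $F(b)$.
\end{itemize}
We regard $\Sigma$ itself as the simplest $\Sigma$-operator. When they are total, $F^\#=\M_0^{F,\#}$ and $\M_1^{F,\#}$ are again $\Sigma$-operators.

A premouse $\M$ is \emph{tame} if there are no $E$ on its sequence and $\delta\in[\mathrm{crit}(E),\lh(E))$ with $\delta$ Woodin in $\M|\lh(E)$. A \emph{non-tame mouse} is a countable, $(\omega_1+1)$-iterable premouse which is not tame. If there is one over some set, in $V$ or in a collapse of $V$, then background constructions and homogeneity give one in $V$ over $\emptyset$.

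\subsection{Square and core models}

\begin{theorem}[Schimmerling--Zeman, \cite{SZ}]\label{sz}
If $\Sigma$ is defined on $H_{\kappa^+}$, $a\in H_{\kappa^+}$ is a base, and $o(Lp^\Sigma(a))=\kappa^+$, then $\square_\kappa$ holds.
\end{theorem}

\begin{theorem}\label{K}
Let $F$ be an operator over $x$. Let $N$ be a transitive model of ZFC which is closed under $F$ and in which $F$ is definable. In $N$, let $a$ be a base with $x\in a$ and $\omega_2\subseteq a$, and let $\kappa>|a|$ be singular. Then the following hold in $N$.
\begin{enumerate}
\item Either $F^\#(a)$ exists, or some $\square_\kappa$-sequence is definable from $a$ over $(H_{\kappa^+},\in,F)$.
\item Suppose $N$ is also closed under $F^\#$ and defines it. Then either $\M_1^{F,\#}(a)$ exists and is iterable by the strategy whose $\Q$-structures are initial segments of $F^\#(\M(\T))$, or some $\square_\kappa$-sequence is definable from $a$ over $(H_{\kappa^+},\in,F^\#)$.
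\end{enumerate}
\end{theorem}

This is a conjunction of standard results. Clause 1 is Jensen's covering lemma together with the canonical square sequence of $L^F[a]$. In clause 2, if the first alternative fails then $K=K^F(a)$ exists (\cite{JS}, \cite{CMI}). It computes $\kappa^+$ \cite{MS}, and its canonical $\square_\kappa$-sequence is definable over $K|\kappa^+$ \cite{SZ}. By a lemma of Schindler \cite{GSS}, for each cardinal $\nu\geq\omega_2$ of $K$, the model $K|(\nu^+)^K$ is the stack of the iterable sound premice which extend $K|\nu$ and project to $\nu$. It is enough to use those without Woodin cardinals. Their strategies are guided by $F^\#$, and for $\nu\leq\kappa$ a Skolem hull argument shows that only trees of size at most $\kappa$ need be tested. Hence $K|\kappa^+$ is definable over $(H_{\kappa^+},\in,F^\#)$.

\subsection{The core model induction}

Let $\mu<\kappa$ be uncountable and let $g\subseteq Coll(\omega,\mu)$ be generic. In $V[g]$ put
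\[\W=Lp(\bR),\qquad \SM=L(\W).\]
A \emph{self-justifying system} is a countable family of sets of reals, closed under complements, each member of which has a scale whose norm relations all lie in the family. A premouse $\PP$ is \emph{$\Gamma$-suitable} if it has a unique Woodin cardinal $\delta^\PP$, it is obtained by stacking $Lp^\Gamma$ $\omega$ times over $\PP|\delta^\PP$, and no $\eta<\delta^\PP$ is Woodin in $Lp^\Gamma(\PP|\eta)$.

\begin{theorem}[Woodin, Steel; \cite{PFA}, \cite{CMI}]\label{guided}
In $V[g]$, suppose $\M\trianglelefteq\W$ satisfies $AD$, and $\Gamma=\Sigma_1^\M$ is inductive-like and satisfies mouse capturing. Suppose some self-justifying system contains a universal $\Gamma$ set and is contained in $\M$, or more generally in the envelope of $\Gamma$. Then there are a base $x\in H_{\mu^+}^V$, a $\Gamma$-suitable $\PP\in V$ over $x$, and an $\omega_1$-strategy for $\PP$ such that:
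\begin{itemize}
\item the strategy has hull condensation;
\item all its non-dropping iterates of $\PP$ are $\Gamma$-suitable;
\item its restriction $\Sigma$ to $V$ belongs to $V$.
\end{itemize}
\end{theorem}

We call such a $\Sigma$ \emph{guided}. Let $\T\in V$ be a tree of limit length by $\Sigma$, and let $b=\Sigma(\T)$. Then one of the following holds.
\begin{itemize}
\item $b$ is determined by a $\Q$-structure. By mouse capturing, $b\in Lp(c)$ for every base $c\in H_{\mu^+}$ containing $x$ and $\T$.
\item $\T$ is \emph{maximal}, meaning that $i^\T_b(\delta^\PP)=\delta(\T)$. Since $i^\T_b$ is continuous at $\delta^\PP$, we have $\cf(\lh(\T))=\cf(\delta^\PP)$.
\end{itemize}

\begin{theorem}[The core model induction]\label{cmi}
Suppose the following hold in $V$.
\begin{enumerate}
\item[(H1)] For every $a\in H_{\kappa^+}$ there are a base $A\in H_{\kappa^+}$ containing $a$ and an elementary $\pi:H\to H_\theta$, with $\theta$ large and $H$ transitive of size $\mu$, such that $\mu\cup\{A,a\}\subseteq\mathrm{ran}(\pi)$ and $Lp(\pi^{-1}(A))\in H$.
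\item[(H2)] Every $\emptyset$-operator on $H_{\mu^+}$ extends to one on $H_{\kappa^+}$. Every guided strategy extends to a $\kappa^+$-strategy with hull condensation.
\item[(H3)] If $F$ is an operator on $H_{\kappa^+}$, then so is $\M_1^{F,\#}$, and $\M_1^{F,\#}(a)$ is $\kappa^+$-iterable as an $F$-premouse for $a\in H_\kappa$.
\end{enumerate}
Then $L(\bR)\vDash AD$ in $V[g]$. If moreover there is no non-tame mouse, then all sets of reals of $\SM$ lie in $\W$, and $\SM\vDash AD^++\Theta=\theta_0+MC$.
\end{theorem}

Here $MC$ says that, for countable transitive $a$, every subset of $a$ which is ordinal definable from parameters in $a\cup\{a\}$ belongs to a mouse over $a$.

Theorem \ref{cmi} is the induction of \cite{PFA}, with the lemmas that depend on the assumptions about $\kappa$ stated as hypotheses. For $\W$ in place of $L(\bR)$ it uses the scale analysis of \cite{KR} and \cite{ST}; see \cite{CMI} and \cite{Sar}. At each ordinal where a new scale appears, the induction produces an $\emptyset$-operator or a guided strategy in $V$. Then (H2) and (H3) supply the mice which prove determinacy at the following levels. Hypothesis (H1) keeps the relevant lower part models countable in $V[g]$. The operators involved determine themselves on generic extensions. Their extensions to $H_{\kappa^+}$ do so too, since a counterexample reflects to a hull of size $\mu$.

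\subsection{Background constructions}

The following facts are from \cite{FSIT}, \cite{DMATM} and \cite{ST}. They are needed only for clause 3 of Theorem \ref{main}.

\begin{theorem}\label{background}
Assume there is no non-tame mouse. Let $\Sigma$ be a $\kappa^+$-strategy which either extends a guided strategy, or is the unique strategy of a sound mouse in $H_{\mu^+}$ projecting to its base. Suppose $\N=\M_1^{\Sigma,\#}(a)$ is $\kappa^+$-iterable, where $\mu\in a\in H_{\mu^+}$, and let $\delta$ be its Woodin cardinal.
\begin{enumerate}
\item $\Sigma$ and the strategy of $\N$ extend to $V[g]$. The model $\N[g]$ is closed under $\Sigma$ and defines it.
\item For $c\in\N|\delta$, the fully backgrounded construction $L[\vec E](c)$ of $\N|\delta$ gives a tame premouse $K$ of height $\delta$. Its levels are $\kappa^+$-iterable, and its extenders witness that $\delta$ is Woodin in $\N$.
\item The construction may be repeated inside $K[g]$, and again inside the resulting model. The levels of these models are $(\omega_1+1)$-iterable in $V[g]$. Each of these constructions is universal: if it is done over $d$, then every sound $d$-mouse which projects to $d$ and has a $(\delta+1)$-strategy in $\N[g]$ is one of its levels.
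\end{enumerate}
\end{theorem}

\section{The proof of Theorem \ref{main}}

From now on $\kappa$ is singular and $\square_\kappa$ fails.

\subsection{Full hulls}

Let $\theta$ be a large regular cardinal, and let $\varepsilon\leq\mu$ be regular and uncountable. Let $S(\mu,\varepsilon)$ be the set of $X\prec H_\theta$ of size $\mu$ such that $\mu\subseteq X$ and $X$ is the union of an increasing chain $\langle X_i:i<\varepsilon\rangle$ of elementary submodels with each $X_i\in X$. This set is stationary. If $\mu^\omega=\mu$, its countably closed members are also stationary.

``Almost all'' means all but a nonstationary subset of $S(\mu,\varepsilon)$. We write $\pi_X:H_X\to H_\theta$ for the inverse of the collapse of $X$, and $a_X=\pi_X^{-1}(a)$. Two facts are used repeatedly.
\begin{itemize}
\item Every subset of $X$ of size less than $\varepsilon$ is contained in some $X_i$.
\item If $\chi\leq\mu$ and $\M_X$ is locally iterable for stationarily many $X$, then $\M$ is locally iterable.
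\end{itemize}

The next lemma is a theorem of ZFC, and we will also apply it in $V[g]$.

\begin{lemma}\label{full}
Let $a$ be a base or the set of reals, and let $L=Lp^\Sigma(a)$. If $\varepsilon>\max(\cf(o(L)),\chi)$, then $L_X=Lp^\Sigma(a_X)$ for almost all $X\in S(\mu,\varepsilon)$.
\end{lemma}

\begin{proof}
The levels of $L_X$ embed into levels of $L$, so $L_X\trianglelefteq Lp^\Sigma(a_X)$. Suppose the initial segment is proper for stationarily many $X$. For such $X$, let $\M^X$ be the least level of $Lp^\Sigma(a_X)$ which extends $L_X$ and projects to $a_X$. We may assume that the least $n$ with $\rho_{n+1}(\M^X)=a_X$ does not depend on $X$.

Fix one such $X$. It is cofinal in $o(L)$, so there is $Z\prec\M^X$ of size less than $\varepsilon$ which is cofinal in $o(L_X)$. Choose $Y=X_i$ containing $a$, $L$ and $\pi_X[Z\cap L_X]$. Let $\bar\M$ be the collapse of $Z$, and let $\bar L$ be the collapse of $Z\cap L_X$. The inclusions induce cofinal maps
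\[\bar L\to L_Y\to L_X.\]
Let $\N$ be the $n$-ultrapower of $\bar\M$ by the long extender of the first map.

By the interpolation lemma there is a map $k:\N\to\M^X$ which extends the second map and is $\Sigma_0$-elementary on $n$th reducts. So $\N$ is locally iterable. The ultrapower preserves soundness, so $\N$ is sound and projects to $a_Y$. Its part below the successor of $a_Y$ is $L_Y$. Hence $\N$ is the least level of $Lp^\Sigma(a_Y)$ which extends $L_Y$ and projects to $a_Y$. In particular, $\N$ depends only on $Y$.

By pressing down, $Y$ and $\N$ are the same for all $X$ in a stationary set $S$. Let $\N^*$ be the $n$-ultrapower of $\N$ by the extender of $\pi_Y:L_Y\to L$. It is the direct limit, over $X\in S$, of the $n$-ultrapowers $\N^X$ of $\N$ by the maps $L_Y\to L_X$. Each $\N^X$ embeds into $\M^X$, by way of the corresponding $k$.

Since $S$ is $\subseteq$-cofinal, every subset of $\N^*$ of size $\chi$ lies in the range of a single $\N^X$. So $\N^*$ is well-founded and locally iterable. It is also sound, projects to $a$, and extends $L$. This contradicts the definition of $L$.
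\end{proof}

By Theorem \ref{sz}, $o(Lp^\Sigma(A))<\kappa^+$ for every base $A\in H_{\kappa^+}$. As $\kappa$ is singular, this ordinal has cofinality less than $\kappa$. In the absence of a code for $V_\kappa$, we obtain a uniform bound as follows.

\begin{lemma}\label{low}
There is an infinite cardinal $\nu<\kappa$ such that every $a\in H_{\kappa^+}$ belongs to a base $A\in H_{\kappa^+}$ with $\cf(o(Lp(A)))\leq\nu$.
\end{lemma}

\begin{proof}
Otherwise choose a counterexample $a_\nu$ for each $\nu<\kappa$. Some base $A\in H_{\kappa^+}$ contains all of them. Taking $\nu=\cf(o(Lp(A)))$ gives a contradiction.
\end{proof}

Fix such a $\nu$. Call a base $A$ \emph{low} if $\cf(o(Lp(A)))\leq\nu$, and call a cardinal $\mu$ \emph{good} if $\nu^{++}\leq\mu<\kappa$. By Lemmas \ref{full} and \ref{low}, (H1) holds for every good $\mu$.

\subsection{Extending operators and strategies}

\begin{lemma}\label{extop}
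\begin{enumerate}
\item If $\mu$ is good, every $\emptyset$-operator on $H_{\mu^+}$ extends to $H_{\kappa^+}$.
\item If $\Sigma$ is defined on $H_{\kappa^+}$, every $\Sigma$-operator on $H_\kappa$ extends to $H_{\kappa^+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the operator, over $x$, and let $a\in H_{\kappa^+}$ be a base containing $x$. In case 1, take a low $A$ containing $a$ and put $\varepsilon=\nu^+$. In case 2, take any base $A\in H_{\kappa^+}$ containing $a$, and let $\mu=\varepsilon<\kappa$ be regular and larger than $|x|$, $\chi$ and $\cf(o(Lp^\Sigma(A)))$.

For almost all $X$ we have $F(A_X)\trianglelefteq Lp^\Sigma(A_X)\in H_X$. Since $F$ relativizes well, $F(a_X)\in H_X$. Press down to fix $\M=\pi_X(F(a_X))$ on a stationary set. Then $\M$ is locally iterable. By elementarity, it is the least level of $Lp^\Sigma(a)$ meeting the definition of $F(a)$. The extension relativizes well, since a counterexample would reflect to a hull.
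\end{proof}

\begin{lemma}\label{extstrat}
If $\mu$ is good, every guided strategy $\Sigma$ extends to a $\kappa^+$-strategy with hull condensation.
\end{lemma}

\begin{proof}
Say that a putative tree $\T\in H_{\kappa^+}$ on $\PP$ is \emph{correct} if $\T_X$ is by $\Sigma$ for every $X\prec H_\theta$ of size $\mu$ with $\mu\cup\{\T\}\subseteq X$. By hull condensation, it is enough that this hold for cofinally many $X$. The models of a correct tree are well-founded, and hulls of correct trees are correct. A correct tree of limit length has at most one correct extension by a cofinal branch. We show that it has one.

Let $\T$ be correct and of limit length, and let $\gamma=\cf(\lh(\T))$. Choose $\varepsilon\in\{\nu^+,\nu^{++}\}$ different from $\cf(\delta^\PP)$. For $X\in S(\mu,\varepsilon)$ containing $\T$, put $b^X=\Sigma(\T_X)$. It suffices to find $b$ with $b_X=b^X$ for cofinally many $X$.

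\emph{Case 1: $\gamma>\mu$.} Then $\lh(\T_X)$ has cofinality $\varepsilon$, so $\T_X$ is not maximal. Let $A$ be a low base containing $\T$ and the base of $\PP$. For almost all $X$ we have $b^X\in Lp(A_X)\in H_X$. Press down on $\pi_X(b^X)$.

\emph{Case 2: $\omega<\gamma\leq\mu$.} Then $X$ is cofinal in $\lh(\T)$, so $\pi_X[b^X]$ generates a cofinal branch $c^X$ of $\T$. As $\gamma>\omega$, the tree $\T$ has only one cofinal branch $b$. So $b_X=b^X$ whenever $b\in X$.

\emph{Case 3: $\gamma=\omega$.} Define $c^X$ as in Case 2. A countable cofinal subset of $\pi_X[b^X]$ is contained in some $X_i$. Pressing down, we get a single $Y\in X$ such that $c^X\cap Y$ is cofinal in $\lh(\T)$, for all $X$ in a stationary set $S$.

Let $X\subseteq X'$ both be in $S$. Since $Y\subseteq X$, the set $d=\pi_X^{-1}[c^{X'}]$ is a cofinal branch of $\T_X$. Moreover, $\T_X{}^\frown d$ is a hull of $\T_{X'}{}^\frown b^{X'}$. Hull condensation gives $d=b^X$, so $c^X=c^{X'}$. Since $S$ is directed, $c^X$ has a constant value $b$ on $S$, and this $b$ works.
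\end{proof}

Thus (H2) holds for every good $\mu$.

\subsection{Reflection at $\kappa^+$}

In \cite{PFA}, core models are built inside models which contain $V_\kappa$ and are therefore correct about iterability. The next lemma provides a substitute.

\begin{lemma}\label{reflect}
Let $F$ be a $\Sigma$-operator on $H_{\kappa^+}$, and let $c\in H_{\kappa^+}$. There is a transitive $N\vDash ZFC$ of height $\kappa^+$, with $c\in N$, such that $N$ is closed under $F$, $F$ is definable in $N$, and
\[(H_{\kappa^+}^N,\in,F)\prec(H_{\kappa^+},\in,F).\]
\end{lemma}

\begin{proof}
Choose a continuous chain $\langle D_\alpha:\alpha<\kappa^+\rangle$ of transitive elementary submodels of $(H_{\kappa^+},\in,F,Lp^\Sigma)$ of size $\kappa$. Let $D_0$ contain $\kappa$, $c$ and the parameters of $F$. Choose also surjections $f_\alpha:\kappa\to D_\alpha$ with $\langle f_\beta:\beta\leq\alpha\rangle\in D_{\alpha+1}$.

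Let $C$ be the club of limit $\alpha$ with $o(D_\alpha)=\alpha$. For $\alpha\in C$, let $a_\alpha$ be the base $D_\alpha$, equipped with the predicate $\langle f_\beta:\beta<\alpha\rangle$.

\begin{claim}
For some $\alpha\in C$, every subset of $\kappa$ in $Lp^\Sigma(a_\alpha)$ belongs to $D_\alpha$.
\end{claim}

Given such an $\alpha$, let $N$ be obtained by stacking $Lp^\Sigma$ over $a_\alpha$, $\kappa^+$ times. Each stage has size $\kappa$, and its subsets in $N$ appear at the next stage. So $N\vDash ZFC$ and $H_{\kappa^+}^N=D_\alpha$. As $F$ relativizes well, $N$ is closed under $F$ and defines it. It remains to prove the claim.

Suppose the claim fails. We build a $\square_\kappa$-sequence. Regard premice over $a_\alpha$ as $J$-structures whose hierarchy begins with the $D_\beta$, $\beta<\alpha$, and count $a_\alpha$ itself as a level. Because of the $f_\beta$, these structures are acceptable above $\kappa$.

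For $\alpha\in C$, let $\M_\alpha$ be the first level of $Lp^\Sigma(a_\alpha)$ over which a subset of $\kappa$ outside $D_\alpha$ is definable. Let $n=n_\alpha$ be least such that some such set is $\Sigma_1$ over the $n$th reduct $R=R_\alpha$ of $\M_\alpha$. Then $\alpha$ is either $o(R)$ or $(\kappa^+)^R$. Let $h$ be the $\Sigma_1$ Skolem function of $R$, and let $h_\gamma$ be its approximation over the $\gamma$th level $R\rest\gamma$.

\emph{Step 1: $R=h[\kappa\times\{p\}]$ for some finite set of ordinals $p$.}
Let $Z$ be the $\Sigma_1$ hull of $\kappa$ together with a parameter defining the new set, the standard parameters of $\M_\alpha$ over $a_\alpha$, and their solidity witnesses. Because of the $f_\beta$, we have $Z\cap D_\alpha=D_\beta$ for some $\beta\in C$ with $\beta\leq\alpha$.

By the downward extension of embeddings, $Z$ collapses to the $n$th reduct of a sound, locally iterable premouse over $a_\beta$ which projects to $a_\beta$. This premouse is a level of $Lp^\Sigma(a_\beta)$, and the new set is definable over it. If $\beta<\alpha$, then $Lp^\Sigma(a_\beta)\in D_\alpha$, which is impossible. So $\beta=\alpha$, and $Z=R$ by soundness.

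Let $p=p_\alpha$ be the least parameter as in Step 1, and put $Z_\gamma=h_\gamma[\kappa\times\{p\}]$.

\emph{Step 2: the approximations.}
We define an increasing continuous sequence $\langle\gamma_i:i<\zeta\rangle$ cofinal in $o(R)$. Let $\gamma_0$ be least with $p\in R\rest\gamma_0$. Given $\gamma_i<o(R)$, let $\xi_i<\kappa$ be least such that $h(\xi_i,p)$ is defined and $h_{\gamma_i}(\xi_i,p)$ is not. It exists because $Z_{\gamma_i}\neq R$. Let $\gamma_{i+1}$ be the least $\gamma$ such that:
\begin{itemize}
\item $h_\gamma(\xi_i,p)$ is defined;
\item $R\rest\gamma_i$ and $Z_{\gamma_i}$ belong to $Z_\gamma$;
\item if $n=0$ and $\M_\alpha$ is active, then $Z_\gamma$ contains a piece of the top predicate covering $Z_{\gamma_i}$.
\end{itemize}
For an extender, the last condition asks for a fragment measuring all sets in $Z_{\gamma_i}$. For a branch, it asks for a node of the branch above all nodes in $Z_{\gamma_i}$. Such a $\gamma$ exists because $Z_{\gamma_i}\in R$ has size at most $\kappa$ in $R$, and $h[\kappa\times\{p\}]=R$.

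The $\xi_i$ are strictly increasing, so $\zeta\leq\kappa$. The ordinals $\beta_i=\sup(Z_{\gamma_i}\cap\alpha)$ are below $\alpha$, and they form an increasing continuous sequence cofinal in $\alpha$.

For limit $i$, the set $Z_{\gamma_i}$ is a cofinal $\Sigma_1$-elementary substructure of $R\rest\gamma_i$, and $Z_{\gamma_i}\cap D_\alpha=D_{\beta_i}$. By the third condition above and downward extension, it collapses to the $n$th reduct of a locally iterable premouse over $a_{\beta_i}$. Call $i$ \emph{sound} if $n_{\beta_i}=n$ and the collapse is $R_{\beta_i}$.

All sufficiently large limit $i<\zeta$ are sound. Indeed, $Z_{\gamma_i}$ eventually contains the standard parameters, their solidity witnesses, and a witness that $p$ is definable from these and $D_\alpha$. The premouse is then a level of $Lp^\Sigma(a_{\beta_i})$. Its $n$th reduct is amenable, has all its subsets of $\kappa$ in $D_{\beta_i}$, and is generated by $\kappa$ and a parameter. So it is $R_{\beta_i}$.

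\emph{Step 3: coherence.}
Let $i$ be sound and let $\beta=\beta_i$. The collapse $\bar p$ of $p$ generates $R_\beta$ over $\kappa$. If $\bar q<\bar p$ did so too, then $\bar p=h^{R_\beta}(\xi,\bar q)$ for some $\xi<\kappa$. This $\Sigma_1$ fact passes up to $R$, contradicting the minimality of $p$. Hence $\bar p=p_\beta$.

Now $h^{R_\beta}(\xi,\bar p)$ is defined if and only if $h_{\gamma_i}(\xi,p)$ is. By induction on $j<i$, the recursion for $\beta$ produces the same $\xi_j$ and the collapses of the $\gamma_j$. So it has length $i$, and it yields the same $\beta_j$ and the same sound $j<i$.

Let $C_\alpha$ be the set of $\beta_i$ such that $i<\zeta$ is a limit and every limit $j\in[i,\zeta)$ is sound. If this set is bounded in $\alpha$, then $\cf(\alpha)=\cf(\zeta)=\omega$, and we replace it by a cofinal $\omega$-sequence, taken from $C$ when possible.

Each $C_\alpha$ is club in $\alpha$ and has order type at most $\kappa$. Each limit point $\beta$ of $C_\alpha$ lies in $C$ and satisfies $C_\beta=C_\alpha\cap\beta$. Copying these sets along the increasing enumeration of $C$ gives a $\square_\kappa$-sequence, a contradiction.
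\end{proof}

\subsection{Woodin cardinals}

\begin{theorem}\label{woodin}
Let $F$ be an operator on $H_{\kappa^+}$ over $x\in H_\kappa$. Then $\M_1^{F,\#}$ is an operator on $H_{\kappa^+}$, and $\M_1^{F,\#}(a)$ is $\kappa^+$-iterable as an $F$-premouse for $a\in H_\kappa$.
\end{theorem}

\begin{proof}
Let $a\in H_\kappa$ be a base containing $x$. Since the mice in question relativize, we may assume $\omega_2\subseteq a$. Apply Lemma \ref{reflect} to $F$ and $a$, obtaining $N$. By elementarity, $\kappa$ is singular in $N$.

The assertion that a given formula defines a $\square_\kappa$-sequence is first order over $H_{\kappa^+}$. So if such a sequence were definable over $(H_{\kappa^+}^N,\in,F)$, the same formula would define one in $V$. By clause 1 of Theorem \ref{K}, $F^\#(a)$ therefore exists in $N$. It is the true $F^\#(a)$, since its linear iterates of length less than $\kappa^+$ are in $N$. Thus $F^\#$ is total on $H_\kappa$, and Lemma \ref{extop} extends it to $H_{\kappa^+}$.

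Now apply Lemma \ref{reflect} to $F^\#$ and $a$. The same reasoning, with clause 2 of Theorem \ref{K}, shows that the resulting model has a version $\M$ of $\M_1^{F,\#}(a)$, which is iterable there by the strategy guided by $F^\#$. That this strategy succeeds on all trees of size at most $\kappa$ is first order over $(H_{\kappa^+},\in,F^\#)$. So $\M$ is $\kappa^+$-iterable in $V$. Thus $\M_1^{F,\#}$ is total on $H_\kappa$, and Lemma \ref{extop} extends it to $H_{\kappa^+}$.
\end{proof}

Starting from the trivial operator and iterating Theorem \ref{woodin}, we get that $\M_n^\#(y)$ exists and is $(\omega_1+1)$-iterable for all $n$ and all reals $y$. This gives PD, which is clause 1 of Theorem \ref{main}.

Theorem \ref{woodin} is also (H3). So Theorem \ref{cmi} applies at every good $\mu$, and clause 2 follows.

\subsection{A hull which is full over the reals}

For clause 3, assume that $\kappa$ is countably closed and that there is no non-tame mouse. Fix a good $\mu$ with $\mu^\omega=\mu$, and a generic $g\subseteq Coll(\omega,\mu)$. By Theorem \ref{cmi}, $\SM\vDash AD^++\Theta=\theta_0+MC$. Write $\Theta=\Theta^\SM=o(\W)$.

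We must show that $\cf(\Theta)>\kappa$. Since $\kappa$ is singular, we assume towards a contradiction that
\[\cf(\Theta)<\kappa.\]
Below, bases $b\in V$ contain $Coll(\omega,\mu)$ and are rudimentarily closed.

\begin{lemma}\label{capture}
\begin{enumerate}
\item Let $b\in H_{\mu^+}^V$ be a base. Every subset of $b[g]$ which is ordinal definable in $\SM$ from members of $b[g]$ belongs to $Lp(b)^V[g]$.
\item For countable $a$, the levels of $Lp^\SM(a)$ are $(\omega_1+1)$-iterable in $V[g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By $MC$, a set as in clause 1 lies in $Lp^\SM(b[g])=Lp^\SM(b)[g]$. By homogeneity, the levels of $Lp^\SM(b)$ and their strategies on $V$ belong to $V$. So $Lp^\SM(b)\trianglelefteq Lp(b)^V$.

For clause 2, let $\M$ be a level projecting to $a$, and let $\Lambda\in\SM$ be its unique strategy. Let $\T$ be a tree by $\Lambda$ of length $\omega_1$. Take a low $A$ containing names for $\M$ and $\T$, and take $X$ of size $\mu$ with $Lp(A_X)\in H_X$. Extend $\pi_X$ to $H_X[g]$.

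The preimage of $\T$ is an initial segment $\T\rest\alpha$. The branch $\Lambda(\T\rest\alpha)$ is ordinal definable in $\SM$ from $\M$ and $\T\rest\alpha$. By clause 1 it lies in $H_X[g]$. Its image under $\pi_X$ is a cofinal branch of $\T$, and is well-founded because $\T$ has length $\omega_1$.
\end{proof}

\begin{lemma}\label{Z}
Let $c\in H_\theta[g]$. There are a countably closed $Z_0\prec H_\theta$ in $V$, of size $\mu$ and with $\mu\subseteq Z_0$, and a base $b\in H_{\mu^+}^V$, with the following properties. Put $Z=Z_0[g]$ and $\sigma=Z\cap\bR$.
\begin{enumerate}
\item $c,\W\in Z$ and $\sigma\in b[g]$.
\item Suppose $\M$ is a level of $Lp(\sigma)^{V[g]}$ which projects to $\sigma$ and belongs to $Lp(b)^V[g]$. Then every subset of $\sigma$ in $\M$ has the form $B\cap\sigma$ with $B\in Z\cap\W$.
\item Every subset of $\sigma$ which is ordinal definable from $\sigma$ in $\SM$ has this form.
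\end{enumerate}
\end{lemma}

\begin{proof}
Choose a regular $\varepsilon'>\max(\cf(\Theta),\mu)$ and a cardinal $\mu'\in[\varepsilon',\kappa)$ with $(\mu')^\omega=\mu'$. Consider the sets $Y[g]$, where $Y\in S(\mu',\varepsilon')^V$ is countably closed in $V$. They form a stationary subset of $S(\mu',\varepsilon')^{V[g]}$.

Apply Lemma \ref{full} in $V[g]$. We get such a $Y$, with $c,\W\in Y[g]$, for which $Y[g]\cap\W$ collapses to $Lp(\tau)$, where $\tau=Y[g]\cap\bR$. As $|Y|<\kappa$, some low base $A$ contains a name for $\tau$.

Now work with hulls of $H_{\theta'}$, for $\theta'$ much larger than $\theta$. Let $S$ be the stationary set of countably closed $X\in S(\mu,\nu^+)$ which contain $Y$, $A$ and names for the objects above, and which satisfy $Lp(A_X)\in H_X$. For $X\in S$ put
\[Z_0=X\cap Y,\qquad b=A_X.\]
Then $Z_0$ is countably closed, $Z=X[g]\cap Y[g]$, and $\sigma=\pi_X^{-1}(\tau)$. So clause 1 holds. Moreover, $\pi_X^{-1}(Lp(\tau))$ is the collapse of $Z\cap\W$.

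Suppose clause 2 fails for every $X\in S$, with witness $\M^X$. Then $\M^X\in H_X[g]$, and $\M^X$ is not a level of $\pi_X^{-1}(Lp(\tau))$. The sets $X[g]$ are stationary in $V[g]$, so we can press down to fix $\M^*=\pi_X(\M^X)$. Cofinally many countable hulls of $\M^*$ are iterable, so $\M^*$ is a level of $Lp(\tau)$. This is a contradiction.

For clause 3, $MC$ puts the given set in a level $\M$ of $Lp^\SM(\sigma)$ which projects to $\sigma$. This level is coded by its theory, which is ordinal definable from $\sigma$ in $\SM$. By Lemma \ref{capture}, $\M$ satisfies the hypothesis of clause 2.
\end{proof}

\subsection{A self-justifying system}

We work in $V[g]$. Let $\lambda=(\delta^2_1)^\SM$. Let $T\in\mathrm{HOD}^\SM$ be a tree on $\omega\times\lambda$ which projects to a universal $\Sigma^2_1$ set $U$ of $\SM$. A \emph{measure} is an ultrafilter of $\SM$ on some $\lambda^n$. We use the following consequences of $AD^++\Theta=\theta_0$ in $\SM$.
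\begin{itemize}
\item The set $\bR\setminus U$ is not Suslin.
\item There is an ordinal definable surjection $z\mapsto E_z$ of $\bR$ onto $\mathcal{P}(\lambda^{<\omega})$.
\item Measures are countably complete and, by a theorem of Kunen, ordinal definable.
\end{itemize}
We write $j_m$ for the ultrapower by $m$, formed with the functions in $\SM$ from $\lambda^n$ into $\Theta$. It acts pointwise on sets and functions of ordinals.

Fix $Z$, $Z_0$ and $\sigma$ as in Lemma \ref{Z}, with $T\in Z$.

\begin{lemma}\label{types}
For every measure $u$ there is a unique measure $m\in Z$ with $m\cap Z=u\cap Z$.
\end{lemma}

\begin{proof}
The set $\{z\in\sigma:E_z\in u\}$ is ordinal definable from $\sigma$ in $\SM$. So it equals $B\cap\sigma$ for some $B\in Z\cap\W$. Put $m=\{E_z:z\in B\}$. The elementarity of $Z$ shows that $m$ is a measure agreeing with $u$ on $Z$, and that it is unique.
\end{proof}

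Let $m\in Z$ be a measure concentrating on $T_v$, where $v\in\omega^n$. The game $G(v,m)$ is played as follows. Put $m_n=m$ and $x\rest n=v$. In round $i\geq n$:
\begin{itemize}
\item Player I plays $x(i)\in\omega$, a node $s_i\in j_{m_i}(T_{x\rest(i+1)})$, and an ordinal $h_i<\Theta$.
\item Player II plays a measure $m_{i+1}\in Z$ which concentrates on $T_{x\rest(i+1)}$ and projects to $m_i$.
\end{itemize}
Write $k_i$ for the canonical map from the ultrapower by $m_i$ to the ultrapower by $m_{i+1}$. Player I must ensure that
\[s_n\supset[\mathrm{id}]_{m_n},\qquad s_{i+1}\supset k_i(s_i),\qquad h_{i+1}<k_i(h_i).\]
The first player unable to move loses, and I wins every infinite run.

In \cite{MW} and \cite{Wil}, player I is defeated with a fine measure or a generic embedding. Here we use the closure of $Z_0$ in $V$, together with the homogeneity of the collapse.

\begin{lemma}\label{game}
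Player I has no winning strategy in $G(v,m)$.
\end{lemma}

\begin{proof}
Suppose he has one. His moves are finite sequences of ordinals, so he can win by always making the least move which keeps a winning position. Let him do so.

Let II answer with the measure $m_{i+1}\in Z$, given by Lemma \ref{types}, such that for all $E\in Z\cap\SM$ with $E\subseteq\lambda^{i+1}$,
\begin{equation}\label{type}
E\in m_{i+1}\iff s_i\in j_{m_i}(E).
\end{equation}
This measure concentrates on $T_{x\rest(i+1)}$. The node $s_i\rest i$ is $[\mathrm{id}]_{m_n}$ if $i=n$, and is $k_{i-1}(s_{i-1})$ if $i>n$. In both cases the projection of $m_{i+1}$ agrees with $m_i$ on $Z$, and hence equals $m_i$. So the moves of II are legal, and the run is infinite.

The run is definable in $V[g]$ from $Z$ and ordinals. Neither $V[g]$ nor $Z=Z_0[g]$ changes when $g$ is modified on a finite set. Consider the indices of the $m_i$ in the canonical enumeration of the measures. By homogeneity, the sequence of these indices lies in $V$. Its entries lie in $Z_0$, which is countably closed in $V$. Therefore
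\[\langle m_i:i\geq n\rangle\in Z.\]

Call a sequence $\langle e_i:i\geq n\rangle$ of ordinals below $\Theta$ \emph{descending} if $e_{i+1}<k_i(e_i)$ for all $i$. The moves $h_i$ form one. By elementarity, $Z$ contains a descending sequence with $e_n$ as small as possible. It also contains functions $f_i\in\SM$ with $[f_i]_{m_i}=e_i$.

The set $\{t:f_{i+1}(t)<f_i(t\rest i)\}$ belongs to $m_{i+1}\cap Z$. So by \eqref{type},
\[e_i':=j_{m_i}(f_{i+1})(s_i)<j_{m_i}(f_i)(s_i\rest i).\]
The right side equals $e_n$ if $i=n$, and equals $k_{i-1}(e'_{i-1})$ if $i>n$. Thus $\langle e'_i:i\geq n\rangle$ is descending and $e_n'<e_n$, a contradiction.
\end{proof}

For a real $x$, let $r_x$ be the rank function of $T_x$, with value $\infty$ on the ill-founded part. For $x\notin U$ and a measure $m$ on $\lambda^n$, put $\varphi_m(x)=[r_x]_m$ if $m$ concentrates on $T_{x\rest n}$, and $\varphi_m(x)=0$ otherwise. Each $\varphi_m$ is ordinal definable in $\SM$. The next two proofs follow arguments of Wilson \cite{Wil}, which build on work of Martin and Jackson.

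\begin{lemma}\label{scale}
The countably many norms $\varphi_m$, for $m\in Z$, form a scale on $\bR\setminus U$.
\end{lemma}

\begin{proof}
Let $x_l\notin U$ converge to $x$. Suppose that, for each $m\in Z$, the values $\varphi_m(x_l)$ are eventually equal to $h(m)$. We show that $[r_x]_m\leq h(m)$ whenever $m\in Z$ concentrates on some $T_{x\rest n}$. This gives lower semicontinuity, and the case $n=0$ gives $x\notin U$.

Suppose that $[r_x]_m>h(m)$. In $G(x\rest n,m)$, let I play the digits of $x$, the ordinals $h_i=h(m_i)$, and nodes $s_i$ with
\[j_{m_i}(r_x)(s_i)\geq h_i.\]
His first move is possible by our supposition. After II plays $m_{i+1}$, we have $h(m_{i+1})<k_i(h(m_i))$, because the corresponding inequality holds for the norms of $x_l$ for all large $l$. So $k_i(s_i)$ has rank greater than $h(m_{i+1})$. It therefore has an immediate extension of rank at least $h(m_{i+1})$.

Thus I can always move, and he has a winning strategy. This contradicts Lemma \ref{game}.
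\end{proof}

\begin{lemma}\label{sjs}
There is a self-justifying system which contains $U$ and is contained in $\W$.
\end{lemma}

\begin{proof}
For $m\in Z$ and $\eta<\Theta$, let $B_{m,\eta}=\{x\notin U:\varphi_m(x)\leq\eta\}$. By lower semicontinuity, the scale of Lemma \ref{scale} restricts to a scale on $B_{m,\eta}$. We claim that these sets are Wadge cofinal in $\SM$.

Suppose instead that they are all reducible to one $B\in\SM$. In $\SM$, list the ordinal definable sets reducible to $B$ as $\langle B_\alpha:\alpha<\xi\rangle$, where $\xi<\Theta$. The prewellordering of $\varphi_m$ is determined by the set
\[I_m=\{\alpha<\xi:\exists\eta\ (B_\alpha=B_{m,\eta})\}\in\SM.\]
By the coding lemma, the subsets of $\xi$ in $\SM$ are coded by reals. So an $\omega$-enumeration of the $I_m$, for $m\in Z$, lies in $\SM$. Then the whole scale lies in $\SM$, and $\bR\setminus U$ is Suslin there. This is false, and the claim follows.

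By Wadge's lemma, every set of reals in $\SM$ is a continuous preimage of some $B_{m,\eta}$. Hence it has a scale each of whose norms lies in $\SM$. Close $\{U\}$ under complements and under the norm relations of such scales.
\end{proof}

\subsection{Finishing the proof}

We first show that $\SM$ sees every sufficiently iterable mouse.

\begin{lemma}\label{max}
Let $\Q\in H_{\mu^+}^V$ be a sound tame premouse over $a$ which projects to $a$ and is $\kappa^+$-iterable in $V$. Then $\Q\trianglelefteq Lp^\SM(a)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the unique strategy of $\Q$. It has hull condensation, so Theorems \ref{woodin} and \ref{background} apply to it. Let $D\subseteq\bR$ code the countable trees of $V[g]$ which are by $\Lambda$. It suffices to show that $D\in\W$.

Take $Z$, $\sigma$ and $b$ as in Lemma \ref{Z}, with $D,\Q\in Z$. Let $\N=\M_1^{\Lambda,\#}(b')$, where $b'\in H_{\mu^+}$ is a base containing $b$ and $\Q$. Let $K_0$ be the $L[\vec E](b)$ of $\N$, and let $K_1$ be the $L[\vec E](\sigma)$ of $K_0[g]$.

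Let $\T$ be a tree by $\Lambda$, of limit length, coded in $\sigma$. By tameness, the $\Q$-structure of the branch $\Lambda(\T)$ is a sound mouse over $\M(\T)$. Its strategy is a tail of $\Lambda$, so it is known to $\N[g]$. By universality, this $\Q$-structure is a level of the $L[\vec E](\M(\T))$ of $K_1$. It is the first level which projects across $\delta(\T)$ or defines a failure of its Woodinness.

Since the $\Q$-structure determines the branch, $K_1$ computes $\Lambda(\T)$ uniformly in $\T$. So $D\cap\sigma$ belongs to some level $\M$ of $K_1$ which projects to $\sigma$.

The premouse $\M$ is $(\omega_1+1)$-iterable in $V[g]$. It is coded by a subset of $b[g]$ in $K_0[g]$, so it belongs to $Lp(b)^V[g]$. By Lemma \ref{Z}, $D\cap\sigma=B\cap\sigma$ for some $B\in Z\cap\W$. Both $D$ and $B$ are in $Z$, so $D=B$.
\end{proof}

The rest of the argument is the standard way of turning a strategy for a suitable mouse into a non-tame mouse, which goes back to Woodin (see \cite{DMATM}).

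Apply Lemma \ref{sjs} and Theorem \ref{guided} to $\Gamma=(\Sigma^2_1)^\SM$, for which $Lp^\Gamma=Lp^\SM$. We obtain a suitable $\PP$ with a guided strategy $\Sigma$. By Lemma \ref{extstrat} and Theorem \ref{woodin}, $\Sigma$ extends to $H_{\kappa^+}$, and $\N=\M_1^{\Sigma,\#}(a)$ exists and is $\kappa^+$-iterable. Here $a\in H_{\mu^+}$ is a base containing $\mu$ and $\PP$.

Let $\delta$ be the Woodin cardinal of $\N$, and let $K$ be the $L[\vec E]$ of $\N|\delta$. The extenders of $K$ witness that $\delta$ is Woodin. So there is $\tau<\delta$ such that the sequence of $K$ has extenders with critical point $\tau$ whose lengths are cofinal in $\delta$.

Inside $\N$, iterate $\PP$ by $\Sigma$ to make $K$ generic for the extender algebra. Let $\T$ be the resulting tree. Still inside $\N$, take an elementary submodel $Y$ of a sufficiently tall level such that
\[a\cup\{\T,K,\tau\}\subseteq Y\qquad\text{and}\qquad Y\cap\delta=\eta<\delta.\]
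Let $\bar\N$ be the collapse of $Y$. By hull condensation, the collapse of $\T$ is by $\Sigma$. So its last model $\R$ is suitable, and $K|\eta$ is generic over $\R$.

Every subset of $\eta$ in $Lp^\SM(K|\eta)$ is ordinal definable from $K|\eta$ in $\SM$. By $MC$ it belongs to
\[Lp^\SM(\R|\delta^\R)[K|\eta]\subseteq\R[K|\eta]\subseteq\bar\N.\]
In $\bar\N$, the extenders of $K|\eta$ witness that $\eta$ is Woodin. Hence
\begin{equation}\label{last}
Lp^\SM(K|\eta)\vDash\text{``$\eta$ is Woodin''}.
\end{equation}

On the other hand, $K$ is tame and $\eta>\tau$, so $\eta$ is not Woodin in $K$. Let $\Q$ be the first level of $K$ over which a failure of the Woodinness of $\eta$ is definable. Since $\eta$ is a cardinal of $K$, the projectum of $\Q$ is $\eta$. By tameness, no extender of $\Q$ overlaps $\eta$. So $\Q$ is a sound tame mouse over $K|\eta$ which projects to $K|\eta$, and it is $\kappa^+$-iterable.

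By Lemma \ref{max}, $\Q\trianglelefteq Lp^\SM(K|\eta)$. This contradicts \eqref{last}. Hence $\cf(\Theta)>\kappa$, and $\SM$ witnesses 3(b) at $\mu$. This completes the proof of Theorem \ref{main}. \qed

\section{Summary}

The failure of $\square_\kappa$ was used in two ways. It bounds the heights of lower part models, which gives full hulls. It also gives the reflection of Lemma \ref{reflect}, which makes core model theory available when $H_\kappa$ is large. Neither use involves cardinal arithmetic.

The statement one would most like is that the failure of $\square_\kappa$ at any singular $\kappa$ yields a non-tame mouse. We have not proved it. Each of the two additional hypotheses enters for one purpose. The bound $\cf(\Theta)<\kappa$ gives a hull which is full over the reals (Lemma \ref{Z}). Countable closure puts the tower of measures inside that hull (Lemma \ref{game}). In particular, a proof in ZFC that determinacy models containing the reals have $\Theta<\aleph_{\omega+1}$ would eliminate alternative 3(b).

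We also do not know whether, for an arbitrary singular $\kappa$, clause 2 can be strengthened to $AD$ in the $L(\bR)$ of $V$ itself.

\end{document}
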